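\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\D{\partial}
\def\half{\frac12}
\def\eps{\epsilon}
\def\FF{{\mathcal F}}
\def\OO{{\mathcal O}}
\def\TT{{\mathcal T}}
\def\BB{{\mathcal B}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{abstract}
We show that the gravity water waves system is locally well-posed, for data of any size and above any bottom, when the initial velocity lies in $H^s$ with $s>\frac d2+1-\mu$. Here $\mu=\frac18$ if $d=1$ and $\mu=\frac14$ if $d\ge2$. For $d\geq 2$ the best value known in this generality was Ai's $\mu=\frac15$. The gain comes from Strichartz estimates with no loss of derivatives, which for $d=1$ include an $L^4L^\infty$ bound left open by Ai. We obtain them by removing the rough part of the coefficients with a change of variables and a normal form. We also show that our range of $s$ is the largest one on which uniform bounds in this class of solutions can hold.
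\end{abstract}

\title{Gravity water waves at the sharp Strichartz threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

This article concerns rough solutions of the gravity water waves system, with data of arbitrary size, in any dimension and above any bottom. Surface tension is neglected.

Fix $d\ge1$ and a connected open container $\OO\subseteq\R^d_x\times\R_y$. At time $t$ the fluid fills
$$\Omega(t)=\{(x,y)\in\OO: y<\eta(t,x)\}.$$
Its boundary consists of the graph $\Sigma(t)$ of $\eta$ and a possibly empty bottom $\Gamma$. Nothing is asked of $\Gamma$ except that, for some $h>0$,
\begin{equation}\label{width}
\{(x,y):\eta(t,x)-h<y<\eta(t,x)\}\subseteq\OO.
\end{equation}
The velocity is the gradient of a harmonic function $\phi$. With $P$ the pressure and $g>0$ the gravitational constant, the motion obeys
\begin{equation}\label{euler}
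\begin{cases}
\D_t\phi+\half|\nabla_{x,y}\phi|^2+P+gy=0&\text{in }\Omega(t),\\
\D_t\eta=\D_y\phi-\nabla_x\eta\cdot\nabla_x\phi,\quad P=0&\text{on }\Sigma(t),\\
\D_n\phi=0&\text{on }\Gamma.
\end{cases}
\end{equation}

We measure regularity by the Sobolev index $s$ of the velocity on the surface, so that the scaling index is $s_c=\frac d2+\half$. The large data Sobolev theory begins with Wu \cite{Wu97,Wu99} and, in finite depth, Lannes \cite{La}. By energy methods Alazard-Burq-Zuily \cite{ABZ14} reached $s>\frac d2+1$, where the velocity is Lipschitz.

Dispersion allows one to go down to $s>\frac d2+1-\mu$ for some $\mu>0$, by a strategy developed for quasilinear wave equations in \cite{BC,Ta,ST}. Alazard-Burq-Zuily \cite{ABZ18} obtained $\mu=\frac1{24}$ for $d=1$ and $\mu=\frac1{12}$ for $d\ge2$, and Ai \cite{Ai1} raised these values to $\frac1{10}$ and $\frac15$. Both works rest on Strichartz estimates which lose derivatives. The lossless estimates, known for smoother solutions from Nguyen \cite{Ng}, correspond to $\mu=\frac18$ and $\mu=\frac14$. For $d=1$, Ai \cite{Ai2} later reached $\mu=\frac18$, with an $L^2$ norm in time in place of the natural $L^4$ norm.

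More is known in infinite depth when a scale invariant norm of the data is small. For $d=1$, Ai-Ifrim-Tataru \cite{AIT} prove well-posedness for $s\ge s_c+\frac14$. Very recently Ifrim-Pineau-Tataru \cite{IPT} reached $s\ge s_c+\frac1{12}$ for $d=2$, $s>s_c$ for $d=3$, and a critical Besov space for $d\ge4$; their rough solutions are unique as limits of regular ones. Within their regime these theorems allow rougher data than ours. They do not cover large data or a bottom, where to our knowledge \cite{Ai1,Ai2} have remained the best results.

Our purpose is to prove the lossless Strichartz estimates in every dimension, in the full generality of \cite{ABZ18,Ai1}, and so to bring the main theorem of \cite{Ai1} to its optimal range of $s$.

\subsection{Equations on the Surface}

Let $\psi=\phi|_{y=\eta}$, write $\nabla=\nabla_x$, and let $G(\eta)\psi=(\D_y\phi-\nabla\eta\cdot\nabla\phi)|_{y=\eta}$ be the Dirichlet to Neumann map. We use the Zakharov-Craig-Sulem form of \eqref{euler},
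\begin{equation}\label{zak}
\begin{cases}
\D_t\eta=G(\eta)\psi,\\
\D_t\psi+g\eta+\dfrac12|\nabla\psi|^2-\dfrac{(\nabla\eta\cdot\nabla\psi+G(\eta)\psi)^2}{2(1+|\nabla\eta|^2)}=0.
\end{cases}
\end{equation}
The pair $(\eta,\psi)$ determines the traces of the velocity and the Taylor coefficient,
$$V=\nabla\phi|_{y=\eta},\qquad B=\D_y\phi|_{y=\eta},\qquad a=-\D_yP|_{y=\eta}.$$
For a rough bottom, all of these objects are constructed variationally in \cite{ABZ14}.

\subsection{Well-posedness Result}

Throughout,
$$(\mu,p_d)=(\tfrac18,4)\quad\text{if }d=1,\qquad(\mu,p_d)=(\tfrac14,2)\quad\text{if }d\ge2,$$
so that $\mu=1/(2p_d)$. For a solution on $I=[0,T]$ we set
\begin{align*}
M_s(T)&=\sup_{t\in I}\big(\|(\eta,\psi)(t)\|_{H^{s+\half}}+\|(V,B)(t)\|_{H^s}\big),\\
Z(t)&=1+\|\eta(t)\|_{W^{r+\half,\infty}}+\|(V,B)(t)\|_{W^{r,\infty}},\qquad Z_r(T)=\|Z\|_{L^{p_d}(I)}.
\end{align*}

\begin{thm}\label{lwp}
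Let $d\ge1$ and
$$s>\frac d2+1-\mu,\qquad 1<r<s-\frac d2+\mu.$$
Suppose that $(\eta_0,\psi_0)\in H^{s+\half}(\R^d)$ and $(V_0,B_0)\in H^s(\R^d)$, that $\eta_0$ satisfies \eqref{width}, and that $a_0\ge a_*>0$. Then for some $T>0$ the system \eqref{zak} has exactly one solution with these data such that
\begin{enumerate}
\item $(\eta,\psi)\in C([0,T];H^{s+\half})\cap L^{p_d}([0,T];W^{r+\half,\infty})$,
\item $(V,B)\in C([0,T];H^s)\cap L^{p_d}([0,T];W^{r,\infty})$,
\item on $[0,T]$ we have $a\ge a_*/2$, and \eqref{width} holds with width $h/2$.
\end{enumerate}
For fixed $h$ and $a_*$, the quantities $T^{-1}$, $M_s(T)$ and $Z_r(T)$ are bounded in terms of the norms of the data.
\end{thm}

\begin{rem}
For $d\ge2$ the range $\frac d2+\frac34<s\le\frac d2+\frac45$ is new. For $d=1$ the range of $s$ is that of \cite{Ai2}, and what is new is the $L^4$ integrability in time.
\end{rem}

The value of $\mu$ in Theorem \ref{lwp} cannot be raised, even for small data in deep water.

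\begin{prop}\label{sharp}
Let $\OO=\R^{d+1}$, $s>s_c$ and $r>1$. Suppose there are $\delta,T,C>0$ such that all Schwartz data with $\psi_0=0$, $\|\eta_0\|_{H^{s+\half}}\le\delta$ and $a_0\ge g/2$ yield smooth solutions on $[0,T]$ with $M_s(T)+Z_r(T)\le C$. Then $r\le s-\frac d2+\mu$. In particular $s>\frac d2+1-\mu$.
\end{prop}

This is not an ill-posedness statement. It says that a theory below our threshold must give up the bound on $Z_r$.

\subsection{Paradifferential Reduction}

We call a solution of \eqref{zak} on $I=[0,T]$, $T\le1$, \emph{regular} if it lies in $C^1(I;H^N)$ for a large $N$ and satisfies \eqref{width} and $a\ge a_*>0$ on $I$. To such a solution we attach the symbols
$$\Lambda=\sqrt{(1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2},\qquad\gamma=\sqrt{a\Lambda}$$
and the linear paradifferential equation
\begin{equation}\label{para}
\D_tu+T_V\cdot\nabla u+iT_\gamma u=f.
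\end{equation}
The letter $\FF$ stands for nondecreasing functions, and $C_*^\alpha$ for the Zygmund spaces. By \cite[Corollary 2.7]{ABZ18}, when $s>\frac d2+\frac34$ and $r>1$, the unknown
\begin{equation}\label{good}
u=V+\langle D\rangle^{-s}\big(T_{\nabla\eta}\langle D\rangle^sB-iT_{\sqrt{a/\Lambda}}\langle D\rangle^s\nabla\eta\big)
\end{equation}
solves \eqref{para} with $\|f(t)\|_{H^s}\le\FF(M_s(T))Z(t)$. This reduces the Cauchy problem to a linear estimate.

\begin{prop}[{\cite[Chapter 3]{ABZ18}, \cite[Section 1.2]{Ai1}}]\label{reduction}
Assume that for all $s,r$ as in Theorem \ref{lwp}, all regular solutions, all $\sigma\in\R$ and all $\mu'<\mu$, the solutions of \eqref{para} satisfy
\begin{equation}\label{holderstr}
\|u\|_{L^{p_d}(I;C_*^{\sigma-\frac d2+\mu'})}\le\FF(M_s(T)+Z_r(T))\big(\|u\|_{L^\infty(I;H^\sigma)}+\|f\|_{L^1(I;H^\sigma)}\big).
\end{equation}
Then Theorem \ref{lwp} holds.
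\end{prop}

In that argument \eqref{holderstr} is applied to \eqref{good} for the a priori bounds, and to differences of solutions for uniqueness and convergence. It is written out in \cite{ABZ18} for the gain available there. Its validity for gains up to the present $\mu$ is recorded in \cite[Section 1.2]{Ai1}, and the well-posedness theorems of \cite{Ai1,Ai2} are deduced from it. We use it in the same way and do not reprove it.

\subsection{Strichartz Estimates}

A pair $(p,q)\in[2,\infty]^2$ is \emph{admissible} if $\frac2p+\frac dq=\frac d2$ and $(p,q)\ne(2,\infty)$. Let $S_\lambda$, $\lambda=1,2,4,\dots$, be the Littlewood-Paley projections. The following is our main estimate.

\begin{thm}\label{str}
Let $d\ge1$, $s>\frac d2+\frac34$ and $r>1$, and consider a regular solution of \eqref{zak}. Let $\sigma\in\R$ and let $(p,q)$ be admissible. If $u\in C(I;H^\sigma)$ solves \eqref{para}, then
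$$\Big(\sum_\lambda\lambda^{2\sigma-\frac3p}\|S_\lambda u\|^2_{L^p(I;L^q)}\Big)^\half\le\FF\big(M_s(T)+\|Z\|_{L^2(I)}\big)\big(\|u\|_{L^\infty(I;H^\sigma)}+\|f\|_{L^1(I;H^\sigma)}\big).$$
\end{thm}

\begin{rem}
These are the exponents of the free flow $e^{-it|D|^{1/2}}$, including the endpoint $p=2$ when $d\ge3$. The case $d=1$, $(p,q)=(4,\infty)$ answers a question raised in the introduction of \cite{Ai2}.
\end{rem}

\begin{proof}[Proof of Theorem \ref{lwp}]
For admissible pairs, $\frac dq+\frac3{2p}=\frac d2-\frac1{2p}$. By Bernstein's inequality, Theorem \ref{str} therefore controls $u$ in $L^p(I;C_*^{\sigma-\frac d2+\frac1{2p}})$. Take $p=4$ if $d=1$, and $p>2$ close to $2$ if $d\ge2$. This gives \eqref{holderstr}, and Proposition \ref{reduction} applies.
\end{proof}

We now outline the proof of Theorem \ref{str}. The first step, in Section \ref{secfreq}, is to pass to a single frequency $\lambda$. Wave packets on a unit time interval can accommodate the frequencies of $V$ up to $\lambda^{1/2}$ and those of $\gamma$ up to $\lambda^{2/3}$. The higher frequencies are too large to be treated as errors, so we conjugate them away.

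The second step, in Section \ref{secint}, finds the structure that allows this. Ai \cite{Ai1} discovered that $V$ is a material derivative up to a smoother term, and in \cite{Ai2} he integrated the full symbol along its Hamilton flow for $d=1$. We show that the functions which are material derivatives up to smoother terms form a class that contains $a$ and $\nabla\eta$, and is stable under nonlinear maps and paradifferential operators.

The third step, in Section \ref{seccov}, is a change of variables. In place of the Lagrangian flow used in \cite{ABZ18,Ai1}, we subtract only the oscillating displacement of the particles at frequencies above $\lambda^{1/2}$, much as in the Lagrangian mean theory of \cite{AM}. The mean drift stays in the transport term, where it is harmless. Straightening it as well would put one of its derivatives into the dispersive symbol.

The fourth step, in Section \ref{secsmooth}, is a Strichartz estimate for smooth symbols with a transport term, by the wave packet method of \cite{KoT,MMT}. Lastly, in Section \ref{secrough}, a normal form in the sense of \cite{Sh} removes the frequencies above $\lambda^{2/3}$ from the dispersive symbol. Conjugations of these two kinds are familiar for smooth water waves, see for instance \cite{AB}, and normal forms are central to \cite{AIT,IPT}. Here they are applied only above a $\lambda$-dependent frequency. This keeps them close to the identity, and it is why no smallness of the data is needed.

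\section{Frequency Localization}\label{secfreq}

\subsection{Notation}

Until the end of Section \ref{secrough} we fix a regular solution as in Theorem \ref{str}. Lowering $r$ only strengthens that theorem, so we assume $r-1<\min(\frac14,s-\frac d2-\frac34)$ and put $\eps=(r-1)/2$. Estimates without a time norm are meant at each $t\in I$. Implicit constants may depend on $M_s(T)$, on the fixed parameters and on the number of derivatives taken, but never on $t$, on $Z$ or on a frequency. Since $1\le Z\in L^2(I)$, errors of size $Z^2$ will be acceptable.

Write
$$\|\cdot\|_\alpha=\|\cdot\|_{W^{\alpha,\infty}},\qquad\zeta=\nabla\eta,\qquad L_U=\D_t+U\cdot\nabla,\qquad L=L_V.$$
According to \cite[Proposition C.1]{ABZ18}, we have $\|a-g\|_{H^{s-\half}}\lesssim1$ and $\|a\|_{\half}+\|La\|_\eps\lesssim Z$. Together with Sobolev embedding this gives
\begin{equation}\label{basic}
\|(V,B)\|_{\frac34+\eps}+\|(\zeta,a)\|_{\frac14}\lesssim1,\qquad\|(V,B)\|_{1+\eps}+\|(\zeta,a)\|_{\half}+\|La\|_\eps\lesssim Z.
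\end{equation}

Let $\varphi$ be real, even and smooth, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For $\kappa>0$ put $S_{\le\kappa}=\varphi(D/\kappa)$ and $S_{>\kappa}=1-S_{\le\kappa}$. Put $S_1=S_{\le1}$, and $S_\nu=S_{\le\nu}-S_{\le\nu/2}$ for dyadic $\nu\ge2$. On symbols these operators act in the space variable. We take
$$T_k=\sum_{\nu\ge2}(S_{\le\nu/8}k)(x,D)S_\nu.$$
Another choice of cutoffs changes $T_k$ by an operator whose order is lower by the H\"older exponent of $k$ (see \cite{Me}). This affects none of the statements we quote or prove.

A \emph{$\lambda$-symbol} is a function $m(x,\xi)$, possibly depending on $t$, which is smooth in $\xi$ and supported in $|\xi|\le100\lambda$. For $0\le\alpha\le1$ we set
$$|m|_\alpha=\max_{|\beta|\le N}\ \sup_\xi\ \lambda^{|\beta|}\|\D_\xi^\beta m(\cdot,\xi)\|_\alpha,$$
with $N$ large. The bounds we prove for these norms hold for every $N$. The calculus of $\lambda$-symbols is collected in Lemma \ref{calc}.

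\subsection{Dyadic Decomposition}

Fix a real $\chi_0\in C_0^\infty(\{\frac1{16}<|\xi|<16\})$ equal to $1$ for $\frac18\le|\xi|\le8$, and let $\gamma_\lambda=\gamma\,\chi_0(\xi/\lambda)$. By \eqref{basic},
\begin{equation}\label{gammabd}
|\gamma_\lambda|_0\lesssim\lambda^\half,\qquad|\gamma_\lambda|_{\half}\lesssim\lambda^\half Z.
\end{equation}
Theorem \ref{str} reduces to the following statement.

\begin{prop}\label{dyadic}
There is $\lambda_0\lesssim1$ with the following property. If $\lambda\ge\lambda_0$, if $u$ has Fourier support in $\{\lambda/2\le|\xi|\le2\lambda\}$, and if
\begin{equation}\label{dyeq}
(L+i\gamma_\lambda(x,D))u=f,
\end{equation}
then for admissible $(p,q)$,
$$\|u\|_{L^p(I;L^q)}\le\FF\big(M_s(T)+\|Z\|_{L^2(I)}\big)\lambda^{\frac3{2p}}\big(\|u\|_{L^\infty(I;L^2)}+\|f\|_{L^1(I;L^2)}\big).$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{str}]
Bernstein's inequality handles the frequencies $\lambda<\max(\lambda_0,8)$. For the others, only the terms with $\lambda/4\le\nu\le4\lambda$ contribute to $S_\lambda T_V\cdot\nabla u$ and $S_\lambda T_\gamma u$. In these terms we replace $S_{\le\nu/8}V$ by $V$ and $S_{\le\nu/8}\gamma$ by $\gamma_\lambda$. By \eqref{basic}, \eqref{gammabd} and Lemma \ref{calc}(i), this costs $O(Z\|S_\nu u\|_{L^2})$ in $L^2$. By Lemma \ref{calc}(ii) and (iii), the commutator of $S_\lambda$ with $L+i\gamma_\lambda(x,D)$ has norm $O(Z)$ on $L^2$. So $S_\lambda u$ solves \eqref{dyeq} with a source $f_\lambda$ satisfying
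$$\|f_\lambda\|_{L^2}\lesssim\|S_\lambda f\|_{L^2}+Z\sum_{\lambda/4\le\nu\le4\lambda}\|S_\nu u\|_{L^2}.$$
By Lemma \ref{calc}(i), $\gamma_\lambda(x,D)$ is self-adjoint up to $O(Z)$. The energy inequality then gives
$$\|S_\lambda u\|_{L^\infty L^2}\le e^{C\|Z\|_{L^1}}\big(\|S_\lambda u(0)\|_{L^2}+\|f_\lambda\|_{L^1L^2}\big).$$
Now apply Proposition \ref{dyadic}, multiply by $\lambda^{\sigma-\frac3{2p}}$, and sum the squares using Minkowski's inequality.
\end{proof}

\section{Integration Along the Vector Field}\label{secint}

\subsection{Identities for the Material Derivative}

Consider the matrix symbol $Q=\Lambda\,\mathrm{Id}-i\zeta\xi^T$. Its determinant $\Lambda^{d-1}(\Lambda-i\zeta\cdot\xi)$ has modulus at least $|\xi|^d$. Hence $Q^{-1}$ is a smooth function of $\zeta$ and $\xi\neq0$, homogeneous of degree $-1$ in $\xi$. Since $Q(x,-\xi)=\overline{Q(x,\xi)}$, the operator $T_{Q^{-1}}$ preserves real functions.

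Apart from \eqref{basic}, the next proposition is all that we use about the system \eqref{zak}.

\begin{prop}[\cite{ABZ14,Ai1}]
We have
\begin{equation}\label{ids}
LB=a-g,\qquad LV=-a\zeta,\qquad L\zeta=\nabla B-\sum_j\zeta_j\nabla V_j,
\end{equation}
and
\begin{equation}\label{aiid}
V=T_{Q^{-1}}L\zeta+\rho,\qquad\|\rho\|_{\frac32}\lesssim Z^2.
\end{equation}
\end{prop}

The first two identities are Euler's equations on the surface \cite[Proposition 4.3]{ABZ14}, and the third is the gradient of $L\eta=B$. Formula \eqref{aiid} is the conclusion of Step 2 in the proof of \cite[Proposition 3.1]{Ai1}. From \eqref{ids} and \eqref{basic} we get
\begin{equation}\label{Lzeta}
\|L\zeta\|_\eps\lesssim Z.
\end{equation}

\subsection{Commutator Estimates}

We call a family of operators $\TT=\TT(t)$ \emph{compatible} if
$$\|\TT u\|_\alpha\lesssim\|u\|_\alpha\quad(0<\alpha<2,\ \alpha\ne1),\qquad\|[L,\TT]u\|_\alpha\lesssim Z\|u\|_\alpha\quad(0<\alpha<1).$$

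\begin{lem}\label{compat}
The following are compatible: $S_{>\kappa}$, uniformly in $\kappa\ge1$; the operators $\TT_j=\D_jT_{Q^{-1}}$; and the paraproduct $T_k$, whenever $\|k\|_0\lesssim1$ and $\|Lk\|_0\lesssim Z$.
\end{lem}

\begin{proof}
Boundedness on H\"older spaces is standard \cite{Me}, so we only treat the commutators. Lemma \ref{calc}(iii), applied to the multiplier $\D^\beta S_{\le\nu/8}$, shows that for any function $k$,
$$\|L\D^\beta S_{\le\nu/8}k\|_0\lesssim\nu^{|\beta|}\big(\|Lk\|_0+Z\|k\|_0\big).$$
Let $A_\nu$ be the term of frequency $\nu$ in the series for $\TT_j$ or $T_k$. By this bound and \eqref{Lzeta}, both $A_\nu$ and $\nu^{-1}\D_lA_\nu$ have the form $m(x,D)$, where $m$ is a $\nu$-symbol vanishing near $\xi=0$ with $|m|_0\lesssim1$ and $|Lm|_0\lesssim Z$. For such a symbol, Lemma \ref{calc}(iii) and (iv) give
$$\|m(x,D)u\|_0\lesssim\nu^{-\alpha}\|u\|_\alpha,\qquad\|[L,m(x,D)]u\|_0\lesssim\nu^{-\alpha}Z\|u\|_\alpha.$$
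Since $\D_l[L,A_\nu]u=[L,\D_lA_\nu]u+\D_lV\cdot\nabla A_\nu u$, it follows that
$$\|[L,A_\nu]u\|_0+\nu^{-1}\|\nabla[L,A_\nu]u\|_0\lesssim\nu^{-\alpha}Z\|u\|_\alpha.$$
For $0<\alpha<1$ we have $\sum_\nu\nu^{-\alpha}\min(1,\nu|z|)\lesssim|z|^\alpha$, so summing in $\nu$ gives the H\"older bound.

Finally, $[L,S_{>\kappa}]=-[L,S_{\le\kappa}]$. The last display holds for the single operator $S_{\le\kappa}$ with $\nu=\kappa$, because its symbol is annihilated by $L$ and the symbol of $\nabla S_{\le\kappa}$ vanishes at $\xi=0$.
\end{proof}

\subsection{Oscillatory Coefficients}

\begin{definition}\label{osc}
A function $c(t,x)$ is \emph{oscillatory} if it can be written as $c=Lb+e$ with
$$\|c\|_{\frac14}+\|b\|_{\frac34+\eps}\lesssim1,\qquad\|c\|_{\half}+\|Lc\|_\eps+\|b\|_{1+\eps}\lesssim Z,\qquad\|e\|_{\frac34}\lesssim Z^2.$$
\end{definition}

Thus the primitive $b$ is half a derivative smoother than $c$, as it would be for a free gravity wave.

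\begin{prop}\label{oscprop}
\leavevmode
\begin{enumerate}
\item[(i)] Compatible operators map oscillatory functions to oscillatory functions.
\item[(ii)] Let $c=(c_1,\dots,c_n)$ have real oscillatory components and take values in a compact convex set, near which $F$ is smooth. Then $F(c)$ is oscillatory. The corresponding $b$ and $e$ may be taken linear in $F$, with bounds proportional to $\|F\|_{C^2}$.
\item[(iii)] The functions $a$ and $\zeta$ are oscillatory.
\end{enumerate}
\end{prop}

\begin{proof}
Part (i) follows from the identities
$$\TT c=L(\TT b)+\big(\TT e-[L,\TT]b\big),\qquad L\TT c=\TT Lc+[L,\TT]c.$$

For (ii), put $k_j=(\D_jF)(c)$. The required bounds on $F(c)$ and on $L(F(c))=\sum_jk_jLc_j$ are immediate. To find $b$ and $e$ we use Bony's paralinearization. For $\nu\ge2$ the kernel of $S_\nu$ has mean zero, so Taylor's formula and $\|c\|_\half\lesssim Z$ give, in $L^\infty$,
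$$S_\nu F(c)=\sum_jk_jS_\nu c_j+O(\nu^{-1}Z^2)=\sum_j(S_{\le\nu/8}k_j)S_\nu c_j+O(\nu^{-1}Z^2).$$
The last error has frequency $O(\nu)$. Summing in $\nu$, we get
$$\Big\|F(c)-\sum_jT_{k_j}c_j\Big\|_{\frac34}\lesssim Z^2.$$
Each $T_{k_j}$ is compatible by Lemma \ref{compat}. So if $c_j=Lb_j+e_j$, part (i) shows that we may take $b=\sum_jT_{k_j}b_j$ and $e=F(c)-Lb$.

For (iii), note that $a=LB+g$ and $a\zeta=L(-V)$ are oscillatory by \eqref{basic} and \eqref{Lzeta}. Since $a\ge a_*$, part (ii) applies to $\zeta=(a\zeta)/a$.
\end{proof}

\section{Change of Variables}\label{seccov}

From now on $\lambda\ge\lambda_0$ is fixed, and $y$ denotes a new horizontal variable. Define
$$\kappa=\lambda^\half,\qquad W=S_{>\kappa}T_{Q^{-1}}\zeta,\qquad y=\Phi(t,x)=x-W(t,x).$$
By \eqref{basic}, $\|T_{Q^{-1}}\zeta\|_{\frac54}\lesssim1$ and $\|T_{Q^{-1}}\zeta\|_{\frac32}\lesssim Z$. Hence
\begin{equation}\label{Wbd}
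\|W\|_0\lesssim\lambda^{-\frac34}Z,\qquad\|\nabla W\|_0\lesssim\min(\lambda^{-\frac18},\lambda^{-\frac14}Z).
\end{equation}
We take $\lambda_0$ so large that the matrix $\nabla W$ has norm at most $\frac15$. Then $\Phi(t,\cdot)$ is a uniformly bilipschitz diffeomorphism of $\R^d$, and we denote its Jacobian matrix by $\Phi'$. Moreover $\D_jW=S_{>\kappa}\TT_j\zeta$ is oscillatory, uniformly in $\lambda$, by Lemma \ref{compat} and Proposition \ref{oscprop}.

Define a vector field $U$ and a real $\lambda$-symbol $m$ by
$$U\circ\Phi=L\Phi=V-LW,\qquad m(t,\Phi(t,x),\xi)=\gamma_\lambda\big(t,x,\Phi'(t,x)^T\xi\big).$$
The chain rule gives
\begin{equation}\label{chain}
L(v\circ\Phi)=(L_Uv)\circ\Phi.
\end{equation}
Also fix $\chi\in C_0^\infty(\{\frac14<|\xi|<4\})$ equal to $1$ for $\frac13\le|\xi|\le3$.

\begin{lem}\label{veq}
Let $u$ be as in Proposition \ref{dyadic}, and let $v=u\circ\Phi^{-1}$. Then
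\begin{equation}\label{veqn}
(L_U+im(y,D))v=f_1,\qquad\|f_1\|_{L^2}\lesssim\|f\|_{L^2}+Z\|u\|_{L^2},
\end{equation}
and for $2\le q\le\infty$,
\begin{equation}\label{vloc}
\|v-\chi(D/\lambda)v\|_{L^q}\lesssim\lambda^{-\frac14}\|v\|_{L^q}.
\end{equation}
\end{lem}

\begin{proof}
For \eqref{veqn}, use \eqref{chain} and Lemma \ref{calc}(v) with $\alpha=\half$. The error has norm at most a multiple of $\lambda^{-\half}\|\nabla W\|_\half|\gamma_\lambda|_0\lesssim Z$.

For \eqref{vloc}, let $n(x,\xi)=\chi(\Phi'(x)^{-T}\xi/\lambda)$. This symbol equals $1$ on the Fourier support of $u$, so $n(x,D)u=u$. Its transform under $\Phi$ is $\chi(\xi/\lambda)$. Now apply Lemma \ref{calc}(v) with $\alpha=\frac14$.
\end{proof}

\subsection{Regularity of the Vector Field}

\begin{prop}\label{Uprop}
We have $\|\nabla(U-S_{\le\kappa}V)\|_0\lesssim\lambda^{-\frac14}Z^2$. Consequently, with $U^\flat=S_{\le\lambda^{3/4}}U$,
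\begin{equation}\label{Ubd}
\begin{gathered}
\|\nabla U\|_0+\|\nabla U^\flat\|_0+\lambda\|U-U^\flat\|_0\lesssim Z^2,\\
\|\D^\alpha U^\flat\|_0\lesssim\lambda^{\frac34|\alpha|-1}Z^2\qquad(|\alpha|\ge2).
\end{gathered}
\end{equation}
\end{prop}

\begin{proof}
Write $V^\kappa=S_{\le\kappa}V$. Since $\Phi$ is bilipschitz, it is enough to bound the gradient of
$$(U-V^\kappa)\circ\Phi=(V^\kappa-V^\kappa\circ\Phi)+(S_{>\kappa}V-LW).$$
By \eqref{Wbd}, the gradient of the first bracket is at most a multiple of
$$\|\nabla^2V^\kappa\|_0\|W\|_0+\|\nabla V^\kappa\|_0\|\nabla W\|_0\lesssim\lambda^{-\frac14}Z^2.$$
For the second, note that $\D_jLW=LS_{>\kappa}\TT_j\zeta+\D_jV\cdot\nabla W$, and that $\TT_jL\zeta=\D_jV-\D_j\rho$ by \eqref{aiid}. Therefore
$$\D_j(S_{>\kappa}V-LW)=S_{>\kappa}\big(\D_j\rho-[L,\TT_j]\zeta\big)+[L,S_{\le\kappa}]\TT_j\zeta-\D_jV\cdot\nabla W.$$
Each of the three terms is $O(\kappa^{-\half}Z^2)$ in $L^\infty$. For the first, the bracket is $O(Z^2)$ in $W^{\half,\infty}$ by \eqref{aiid} and Lemma \ref{compat}. For the second we use Lemma \ref{calc}(iii) and $\|\TT_j\zeta\|_\half\lesssim Z$. For the third we use \eqref{Wbd}. This proves the first claim, and with it the bounds on $\nabla U$ and $\nabla U^\flat$.

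For large $\lambda$ we have $S_{>\lambda^{3/4}}V^\kappa=0$. So $U-U^\flat=S_{>\lambda^{3/4}}(U-V^\kappa)$ is $O(\lambda^{-\frac34-\frac14}Z^2)$. Lastly,
$$\|\D^\alpha U^\flat\|_0\lesssim\lambda^{\half(|\alpha|-1)}Z+\lambda^{\frac34(|\alpha|-1)-\frac14}Z^2,$$
and $\half(|\alpha|-1)\le\frac34|\alpha|-1$ when $|\alpha|\ge2$.
\end{proof}

\subsection{Symbol Structure and Curvature}

\begin{prop}\label{mprop}
There are $\lambda$-symbols $b,e$ such that $m=L_Ub+e$ and
\begin{equation}\label{mbd}
|m|_{\frac14}+|b|_{\frac34+\eps}\lesssim\lambda^\half,\qquad|m|_\half+|L_Um|_0+|b|_1\lesssim\lambda^\half Z,\qquad|e|_{\frac34}\lesssim\lambda^\half Z^2.
\end{equation}
In addition, $|(\D_\xi^2m)^{-1}|\lesssim\lambda^{\frac32}$ for $\lambda/4\le|\xi|\le4\lambda$.
\end{prop}

\begin{proof}
The components of $c=(a,\zeta,\nabla W)$ are oscillatory, and $c$ takes values in a compact convex set of the form $\{a_*\le a\le C,\ |\zeta|\le C,\ |\nabla W|\le\frac15\}$. By homogeneity,
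$$m(t,\Phi(t,x),\xi)=\lambda^\half F(c(t,x),\xi/\lambda),$$
where $F$ is a fixed smooth function, compactly supported in its last argument. Apply Proposition \ref{oscprop}(ii) to $F(\cdot,\xi/\lambda)$. The construction is linear in $F$, so it commutes with $\D_\xi$ and preserves the support in $\xi$. Now compose with $\Phi^{-1}$. This turns $L$ into $L_U$, and it preserves the norms $\|\cdot\|_\alpha$, $0\le\alpha\le1$, up to constants. We obtain \eqref{mbd}.

For $\lambda/4\le|\xi|\le4\lambda$ the cutoff in $m$ equals $1$. There $m=\sqrt a\,|E\xi|^\half$, with
$$E=\big((1+|\zeta|^2)\mathrm{Id}-\zeta\zeta^T\big)^\half\Phi'^T,\qquad|E|+|E^{-1}|\lesssim1.$$
The Hessian of $|\xi|^\half$ has eigenvalue $-\frac14|\xi|^{-\frac32}$ in the radial direction and $\half|\xi|^{-\frac32}$ in the others. This gives the last claim.
\end{proof}

\section{Strichartz Estimates for Smooth Symbols}\label{secsmooth}

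In this section only, $U$ is any bounded real vector field and $m$ is any real $\lambda$-symbol, both continuous in $t$ and smooth in $y$, such that
\begin{gather}
\|\nabla U\|_0\lesssim Z^2,\qquad\|\D^\alpha U\|_0\lesssim\lambda^{\frac34|\alpha|-1}Z^2\quad(|\alpha|\ge2),\label{H1}\\
|m|_0\lesssim\lambda^\half,\qquad|\D_y^\alpha m|_0\lesssim\lambda^{\frac16+\frac23|\alpha|}Z\quad(|\alpha|\ge1),\qquad|L_Um|_0\lesssim\lambda^\half Z^2,\label{H2}\\
|(\D_\xi^2m)^{-1}|\lesssim\lambda^{\frac32}\qquad(\lambda/4\le|\xi|\le4\lambda).\label{H3}
\end{gather}
Let $H=U\cdot\xi+m$. Its Weyl quantization satisfies $iH^w=U\cdot\nabla+\half\dv U+im^w$. So $\D_t+iH^w$ has a unitary propagator $S(t,t')$, which preserves the Schwartz class.

Let $\delta>0$ be a small constant, to be fixed in Lemma \ref{flow}. Let $J\subseteq I$ be an interval and $\BB$ a ball with
\begin{equation}\label{JB}
\int_JZ^2\,dt\le\delta,\qquad\BB=\{|\xi-\xi_*|\le\delta\lambda\},\qquad\lambda/4\le|\xi_*|\le4\lambda.
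\end{equation}
We write $2\BB$ and $\half\BB$ for its concentric dilates. Fix $t_0<t_1$ in $J$ with $\tau=t_1-t_0\ge\lambda^{-\half}$. The associated length scale is
$$\ell=\tau^\half\lambda^{-\frac34},\qquad\lambda^{-1}\le\ell\le\lambda^{-\frac34}.$$
On this scale, \eqref{H1} implies
\begin{equation}\label{Uscaled}
\ell^{|\alpha|-1}|\D^\alpha U|\lesssim Z^2\quad(|\alpha|\ge1),\qquad\lambda\ell^{|\alpha|}|\D^\alpha U|\lesssim Z^2\quad(|\alpha|\ge2),
\end{equation}
and \eqref{H2} implies, for $|\alpha|+|\beta|\ge2$,
\begin{equation}\label{mscaled}
\ell^{|\alpha|-|\beta|}|\D_y^\alpha\D_\xi^\beta m|\lesssim
\begin{cases}
\lambda^\half(\ell\lambda)^{-2}=\tau^{-1},&\alpha=0,\\
\lambda^{\frac56}\ell(\ell\lambda)^{-1}Z\le Z,&|\alpha|=1,\\
\lambda^{\frac16-\frac1{12}|\alpha|}Z\le Z,&|\alpha|\ge2.
\end{cases}
\end{equation}

\subsection{The Hamilton Flow}

Let $(y^t,\xi^t)$ solve $\dot y^t=H_\xi$, $\dot\xi^t=-H_y$, with value $(y,\xi)$ at time $t_0$.

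\begin{lem}\label{flow}
Let $\delta$ be small in terms of the constants in \eqref{H1}--\eqref{H3}. Then $|\xi^t|\lesssim\lambda$ for $\xi\in2\BB$ and $t\in J$. Moreover, for each $y$ the map $\xi\mapsto y^{t_1}$ is injective on $2\BB$, with $|\det\D_\xi y^{t_1}|\gtrsim\ell^{2d}$.
\end{lem}

\begin{proof}
The constants in this proof do not depend on $\delta$. We have $|\dot\xi^t|\lesssim Z^2(|\xi^t|+\lambda)$, so Gronwall's inequality gives $|\xi^t|\lesssim\lambda$.

The matrices $Y=\ell^{-2}\D_\xi y^t$ and $\Xi=\D_\xi\xi^t$ solve
$$\dot Y=H_{\xi y}Y+\ell^{-2}m_{\xi\xi}\Xi,\qquad\dot\Xi=-\ell^2H_{yy}Y-H_{y\xi}\Xi,\qquad Y(t_0)=0,\quad\Xi(t_0)=\mathrm{Id}.$$
By \eqref{Uscaled} and \eqref{mscaled}, along the trajectory we have $|H_{y\xi}|+\ell^2|H_{yy}|\lesssim Z^2$ and $\ell^{-2}|m_{\xi\xi}|\lesssim\tau^{-1}$. So $Y$ and $\Xi$ are $O(1)$ on $[t_0,t_1]$. Returning to the equations, we find $\Xi=\mathrm{Id}+O(\delta)$, and then
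$$Y(t_1)=\frac1\tau\int_{t_0}^{t_1}\lambda^{\frac32}m_{\xi\xi}(t,y^t,\xi^t)\,dt+O(\delta).$$
By \eqref{H2},
$$\frac d{dt}m_{\xi\xi}(t,y^t,\xi^t)=L_Um_{\xi\xi}+m_\xi\cdot\nabla_ym_{\xi\xi}+\dot\xi^t\cdot\nabla_\xi m_{\xi\xi}=O(\lambda^{-\frac32}Z^2).$$
Since also $|\xi-\xi_*|\le2\delta\lambda$, we conclude that
$$\ell^{-2}\D_\xi y^{t_1}=A+O(\delta),\qquad A=\lambda^{\frac32}m_{\xi\xi}(t_0,y,\xi_*).$$
The matrix $A$ does not depend on $\xi$, and $|A^{-1}|\lesssim1$ by \eqref{H3}. For small $\delta$ this gives the bound on the determinant. Integrating along segments in $2\BB$ gives injectivity.
\end{proof}

\subsection{Wave Packets}

With $\delta$ now fixed, choose a Schwartz function $\Psi$ with $\|\Psi\|_{L^2}=1$ and with Fourier support in the ball of radius $\delta$ about the origin. Set
$$\Psi_{y,\xi}(z)=\ell^{-\frac d2}e^{i\xi\cdot(z-y)}\Psi\Big(\frac{z-y}\ell\Big).$$
The next lemma follows the method of \cite{KoT,MMT}. We give the proof because $\D_y^2H$ grows in $\xi$, so that $H$ is outside the symbol classes treated there.

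\begin{lem}\label{packet}
For $\xi\in2\BB$ we have $|S(t_1,t_0)\Psi_{y,\xi}(z)|\lesssim\ell^{-\frac d2}\langle(z-y^{t_1})/\ell\rangle^{-d-1}$.
\end{lem}

\begin{proof}
Let $\vartheta(t)=\int_{t_0}^t(\xi\cdot H_\xi-H)$, integrated along the trajectory. Define $\mathcal G$ by
$$S(t,t_0)\Psi_{y,\xi}(z)=\ell^{-\frac d2}e^{i\vartheta(t)}e^{i\xi^t\cdot(z-y^t)}\,\mathcal G\Big(t,\frac{z-y^t}\ell\Big).$$
Then $\mathcal G(t_0)=\Psi$, and Hamilton's equations give $(\D_t+iR^w)\mathcal G=0$. Here $R$ is the real symbol
$$R(t,x,\omega)=H(t,y^t+\ell x,\xi^t+\ell^{-1}\omega)-H-\ell H_y\cdot x-\ell^{-1}H_\xi\cdot\omega,$$
with the last three terms evaluated at $(t,y^t,\xi^t)$. Writing $X=(x,\omega)$, we claim that
\begin{equation}\label{Rbd}
|\D_X^\beta R|\lesssim(Z^2+\tau^{-1})\langle X\rangle,\qquad|\beta|\ge1.
\end{equation}
The contribution of $m$ vanishes to second order at $X=0$, so for it \eqref{Rbd} follows from \eqref{mscaled}. The contribution of $U\cdot\xi$ is
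$$\ell^{-1}\big(U(y^t+\ell x)-U(y^t)\big)\cdot\omega+\big(U(y^t+\ell x)-U(y^t)-\ell(x\cdot\nabla)U(y^t)\big)\cdot\xi^t.$$
Its two terms satisfy \eqref{Rbd} by the two bounds in \eqref{Uscaled}, respectively.

Let $\|\mathcal G\|_{(k)}=\sum_{|\alpha|+|\beta|\le k}\|x^\alpha D^\beta\mathcal G\|_{L^2}$. Suppose that a symbol $n$ and all its derivatives are $O(\langle X\rangle)$. Then $n=n_0+\sum_jn_jX_j$, where $n_0=n\langle X\rangle^{-2}$ and $n_j=X_jn_0$ are bounded with all their derivatives. The operator $(n_jX_j)^w-n_j^wX_j^w$ is a constant times the quantization of a derivative of $n_j$. So the Calder\'on-Vaillancourt theorem gives $\|n^w\mathcal G\|_{L^2}\lesssim\|\mathcal G\|_{(1)}$.

Now $[x_j,R^w]=i(\D_{\omega_j}R)^w$ and $[D_j,R^w]=-i(\D_{x_j}R)^w$. Hence for $|\alpha|+|\beta|\le k$, the commutator $[x^\alpha D^\beta,R^w]$ is a linear combination of operators $(\D_X^{\beta'}R)^wx^{\alpha''}D^{\beta''}$ with $|\beta'|\ge1$ and $|\alpha''|+|\beta''|\le k-1$. Since $R^w$ is symmetric, \eqref{Rbd} yields
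$$\frac d{dt}\|\mathcal G\|_{(k)}\lesssim(Z^2+\tau^{-1})\|\mathcal G\|_{(k)}.$$
The factor $Z^2+\tau^{-1}$ has integral at most $1+\delta$ over $[t_0,t_1]$. Thus $\|\mathcal G(t_1)\|_{(k)}\lesssim1$ for every $k$, and Sobolev embedding completes the proof.
\end{proof}

\subsection{Dispersive and Strichartz Estimates}

Let $\Pi$ be a Fourier multiplier whose symbol is a real bump function supported in $\BB$ and equal to $1$ on $\half\BB$.

\begin{prop}\label{disp}
For $t,t'\in J$ we have $\|\Pi S(t,t')\Pi\|_{L^1\to L^\infty}\lesssim\lambda^{\frac{3d}4}|t-t'|^{-\frac d2}$.
\end{prop}

\begin{proof}
If $|t-t'|\le\lambda^{-\half}$, Bernstein's inequality gives the bound $\lambda^d$, which suffices. Otherwise, after taking adjoints if necessary, we may assume $(t,t')=(t_1,t_0)$.

Let $u\in L^1$ have Fourier support in $\BB$. The Fourier support of $\Psi_{y,\xi}$ lies within distance $\delta/\ell\le\delta\lambda$ of $\xi$. So the inversion formula for the wave packet transform reads
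$$u=(2\pi)^{-d}\int_{\R^d}\int_{2\BB}\langle u,\Psi_{y,\xi}\rangle\Psi_{y,\xi}\,d\xi\,dy.$$
Clearly $\int\sup_\xi|\langle u,\Psi_{y,\xi}\rangle|\,dy\lesssim\ell^{\frac d2}\|u\|_{L^1}$. By Lemma \ref{packet} and the change of variables $\xi\mapsto y^{t_1}$ from Lemma \ref{flow},
$$\int_{2\BB}|S(t_1,t_0)\Psi_{y,\xi}(z)|\,d\xi\lesssim\ell^{-\frac d2}\ell^{-2d}\ell^d.$$
Hence $\|S(t_1,t_0)u\|_{L^\infty}\lesssim\ell^{-d}\|u\|_{L^1}$, and $\ell^{-d}=\lambda^{\frac{3d}4}\tau^{-\frac d2}$. It remains to note that $\Pi$ is bounded on $L^1$ and $L^\infty$.
\end{proof}

\begin{cor}\label{smoothstr}
If $w$ has Fourier support in $\half\BB$ and $(p,q)$ is admissible, then
$$\|w\|_{L^p(J;L^q)}\lesssim\lambda^{\frac3{2p}}\big(\|w\|_{L^\infty(J;L^2)}+\|(\D_t+iH^w)w\|_{L^1(J;L^2)}\big).$$
\end{cor}

\begin{proof}
Fix $t'\in J$ and rescale space by $\lambda^{\frac34}$. By unitarity and Proposition \ref{disp}, the operators $1_J(t)\Pi S(t,t')$ then satisfy the energy and decay hypotheses of Keel-Tao \cite[Theorem 1.2]{KeT}, with decay rate $d/2$. Scaling back, they map $L^2$ to $L^pL^q$ with norm $O(\lambda^{\frac{3d}4(\half-\frac1q)})=O(\lambda^{\frac3{2p}})$. Since $w=\Pi w$, the claim follows from Duhamel's formula and Minkowski's inequality.
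\end{proof}

\section{Strichartz Estimates for Oscillatory Symbols}\label{secrough}

We return to the objects $U$, $m$, $b$, $e$ and $v$ of Section \ref{seccov}.

\subsection{The Normal Form}

Define
$$\nu=\lambda^{\frac23},\qquad m^\flat=S_{\le\nu}m,\qquad m^\sharp=S_{>\nu}m,\qquad\theta=S_{>\nu}b,$$
and write $A^\flat=m^\flat(y,D)$, $A^\sharp=m^\sharp(y,D)$ and $\Theta=\theta(y,D)$. From \eqref{mbd},
\begin{equation}\label{thetabd}
|\theta|_0\lesssim\min(\lambda^{-\frac23\eps},\lambda^{-\frac16}Z),\qquad|\theta|_1\lesssim\lambda^\half Z,\qquad|m^\sharp|_0\lesssim\lambda^{\frac16}Z.
\end{equation}
Thus $A^\sharp$ is too large, by a factor $\lambda^{\frac16}$, to be an error term. The following correction cancels it.

\begin{prop}\label{nf}
The function $w=v+i\Theta v$ satisfies
\begin{equation}\label{weq}
\|w\|_{L^2}\lesssim\|u\|_{L^2},\qquad\|(L_U+iA^\flat)w\|_{L^2}\lesssim\|f\|_{L^2}+Z^2\|u\|_{L^2}.
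\end{equation}
If $\lambda_0$ is large enough, then also
\begin{equation}\label{recover}
\|u\|_{L^q}\lesssim\|\chi(D/\lambda)w\|_{L^q},\qquad2\le q\le\infty.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{calc}(i), $\Theta$ has norm $O(\lambda^{-\frac23\eps})$ on every $L^q$. This gives the first bound in \eqref{weq}. Together with \eqref{vloc}, it also gives $\|v-\chi(D/\lambda)w\|_{L^q}\le\half\|v\|_{L^q}$ for large $\lambda$. Since $\|v\|_{L^q}\approx\|u\|_{L^q}<\infty$, we obtain \eqref{recover}.

By \eqref{veqn}, $(L_U+iA^\flat)v=f_1-iA^\sharp v$. Consequently
$$(L_U+iA^\flat)w=(1+i\Theta)f_1+i\big([L_U,\Theta]-A^\sharp\big)v+\Theta A^\sharp v-[A^\flat,\Theta]v.$$
The first term is controlled by \eqref{veqn}. We show that each of the three operators acting on $v$ has norm $O(Z^2)$ on $L^2$.

Since $m=L_Ub+e$, we have
$$L_U\theta-m^\sharp=-S_{>\nu}e-[L_U,S_{\le\nu}]b.$$
By Lemma \ref{calc}(iii), \eqref{Ubd} and \eqref{mbd},
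$$|L_U\theta-m^\sharp|_0\lesssim\nu^{-\frac34}\big(|e|_{\frac34}+\|\nabla U\|_0|b|_{\frac34}\big)\lesssim\nu^{-\frac34}\lambda^\half Z^2=Z^2.$$
By the same lemma, $[L_U,\Theta]-(L_U\theta)(y,D)$ has norm $O(\|\nabla U\|_0|\theta|_0)=O(Z^2)$. This handles $[L_U,\Theta]-A^\sharp$.

Next, \eqref{thetabd} gives $\|\Theta A^\sharp\|\lesssim\lambda^{-\frac16}Z\cdot\lambda^{\frac16}Z=Z^2$.

Finally, we compare both $A^\flat\Theta$ and $\Theta A^\flat$ with $(m^\flat\theta)(y,D)$ using Lemma \ref{calc}(ii). This gives
\[\|[A^\flat,\Theta]\|\lesssim\lambda^{-1}|m^\flat|_0|\theta|_1+\lambda^{-\half}|\theta|_0|m^\flat|_\half\lesssim Z.\qedhere\]
\end{proof}

\subsection{Proof of Proposition \ref{dyadic}}

\subsubsection*{Step 1}
We check that $(U^\flat,m^\flat)$ satisfies the hypotheses of Section \ref{secsmooth}. Condition \eqref{H1} is contained in \eqref{Ubd}. By \eqref{mbd}, $|m^\flat|_0\lesssim\lambda^\half$, and for $|\alpha|\ge1$,
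$$|\D_y^\alpha m^\flat|_0\lesssim\nu^{|\alpha|-\half}|m|_\half\lesssim\lambda^{\frac16+\frac23|\alpha|}Z.$$
Next,
$$L_{U^\flat}m^\flat=S_{\le\nu}L_Um+[L_U,S_{\le\nu}]m-(U-U^\flat)\cdot\nabla m^\flat.$$
In the norm $|\cdot|_0$ these terms are bounded by multiples of $\lambda^\half Z$, $\lambda^\half Z^2$ and $\lambda^{-1}Z^2\cdot\nu\lambda^\half$. This proves \eqref{H2}. Lastly, $|m-m^\flat|_0\lesssim\nu^{-\frac14}\lambda^\half$. So for large $\lambda_0$, condition \eqref{H3} follows from Proposition \ref{mprop}.

\subsubsection*{Step 2}
Let $\delta$ be given by Lemma \ref{flow}. Write $\chi=\sum_j\chi_j$ as a finite sum of smooth functions, each supported in a ball of radius $\delta/2$ centered in $\{\frac14\le|\xi|\le4\}$. Put $w_j=\chi_j(D/\lambda)w$ and $H=U^\flat\cdot\xi+m^\flat$. Then
\begin{align*}
(\D_t+iH^w)w_j={}&\chi_j(D/\lambda)(L_U+iA^\flat)w+[L_U+iA^\flat,\chi_j(D/\lambda)]w\\
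&-(U-U^\flat)\cdot\nabla w_j+\tfrac12(\dv U^\flat)w_j+i\big((m^\flat)^w-A^\flat\big)w_j.
\end{align*}
Every term but the first is $O(Z^2\|w\|_{L^2})$ in $L^2$. This follows from \eqref{Ubd}, Lemma \ref{calc}(i)--(iii) and the bound $|m^\flat|_\half\lesssim\lambda^\half Z$. With \eqref{weq} we get
$$\|(\D_t+iH^w)w_j\|_{L^2}\lesssim\|f\|_{L^2}+Z^2\|u\|_{L^2}.$$

\subsubsection*{Step 3}
Divide $I$ into at most $1+\delta^{-1}\|Z\|^2_{L^2(I)}$ intervals $J$ satisfying \eqref{JB}. On each of them, \eqref{recover} and Corollary \ref{smoothstr} give
$$\|u\|_{L^p(J;L^q)}\lesssim\sum_j\|w_j\|_{L^p(J;L^q)}\lesssim\lambda^{\frac3{2p}}\big(\|u\|_{L^\infty(J;L^2)}+\|f\|_{L^1(J;L^2)}\big).$$
The number of intervals does not depend on $\lambda$, so summing over them proves the proposition.\qed

\section{Sharpness of the Threshold}

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $\eta_*\ne0$ be a real Schwartz function with Fourier support in $\{\half\le|\xi|\le2\}$. For large $\lambda$ take
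$$\eta_0(x)=\lambda^{\frac d2-s-\half}\eta_*(\lambda x),\qquad\psi_0=0.$$
If $\eta_*$ is small enough, then $\|\eta_0\|_{H^{s+\half}}\le\delta$ for all $\lambda\ge1$. The fluid starts at rest, so initially $P+gy$ is the harmonic extension of $g\eta_0$, and
$$a_0=g-g\,\frac{G(\eta_0)\eta_0+|\nabla\eta_0|^2}{1+|\nabla\eta_0|^2}.$$
For $s_c<s'<s$ we have $\eta_0\to0$ in $H^{s'+\half}$ as $\lambda\to\infty$. Hence $G(\eta_0)\eta_0\to0$ in $H^{s'-\half}\subset L^\infty$, by \cite[Section 3]{ABZ14}. So $a_0\ge g/2$ for large $\lambda$, and the hypothesis applies.

Conservation of energy gives $\langle G(\eta)\psi,\psi\rangle\le g\|\eta_0\|_{L^2}^2$. The surfaces are uniformly Lipschitz because $M_s(T)\le C$. So Dirichlet's principle gives
$$\langle G(\eta)\eta_0,\eta_0\rangle\lesssim\|\eta_0\|_{H^\half}^2\lesssim\lambda\|\eta_0\|_{L^2}^2.$$
Since $G(\eta)$ is symmetric and nonnegative, the Cauchy-Schwarz inequality yields
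$$\Big|\frac d{dt}\langle\eta(t),\eta_0\rangle\Big|=|\langle G(\eta)\psi,\eta_0\rangle|\lesssim\lambda^\half\|\eta_0\|_{L^2}^2.$$
Thus there is $c>0$, independent of $\lambda$, such that for $0\le t\le c\lambda^{-\half}$,
$$\tfrac12\|\eta_0\|_{L^2}^2\le\langle\eta(t),\eta_0\rangle\lesssim\lambda^{-r-\half}\|\eta(t)\|_{W^{r+\half,\infty}}\|\eta_0\|_{L^1}.$$
The second inequality uses the Fourier support of $\eta_0$. It follows that $Z(t)\gtrsim\lambda^{r+\frac d2-s}$ on this time interval, and therefore
$$C\ge Z_r(T)\gtrsim\lambda^{r+\frac d2-s-\frac1{2p_d}}.$$
Letting $\lambda\to\infty$ gives $r\le s-\frac d2+\mu$.
\end{proof}

\appendix

\section{Symbolic Calculus at a Fixed Frequency}

\begin{lem}\label{calc}
Let $m,n$ be $\lambda$-symbols, $0<\alpha\le1$ and $1\le q\le\infty$. Let $\|\cdot\|$ denote the operator norm on $L^q$.
\begin{enumerate}
\item[(i)] $\|m(x,D)\|\lesssim|m|_0$ and $\|m(x,D)-m^w\|\lesssim\lambda^{-\alpha}|m|_\alpha$.
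\item[(ii)] $\|m(x,D)n(x,D)-(mn)(x,D)\|\lesssim\lambda^{-\alpha}|m|_0|n|_\alpha$. The difference vanishes if $n$ does not depend on $x$.
\item[(iii)] The operator $\mathcal E=[L_U,m(x,D)]-(L_Um)(x,D)$ satisfies
$$\|\mathcal E\|\lesssim\|\nabla U\|_0|m|_0,\qquad\|\mathcal Eu\|_0\lesssim\lambda^{-\alpha}\|\nabla U\|_0|m|_0\|u\|_\alpha.$$
\item[(iv)] If $m(x,0)=0$, then $\|m(x,D)u\|_0\lesssim\lambda^{-\alpha}|m|_0\|u\|_\alpha$.
\item[(v)] Let $\Phi(x)=x-W(x)$ with $|\nabla W|\le\frac15$, and define $m^\Phi(\Phi(x),\xi)=m(x,\Phi'(x)^T\xi)$. Then
$$\|m(x,D)(v\circ\Phi)-(m^\Phi(y,D)v)\circ\Phi\|_{L^q}\lesssim\lambda^{-\alpha}\|\nabla W\|_\alpha|m|_0\|v\|_{L^q}.$$
\end{enumerate}
\end{lem}

\begin{proof}
We have $m(x,D)u(x)=\int K_m(x,z)u(x-z)\,dz$, where $K_m$ is the inverse Fourier transform of $m$ in $\xi$. Integration by parts gives, for $0\le\alpha\le1$,
$$\|K_m(\cdot,z)\|_\alpha+\lambda^{-1}\|\nabla_zK_m(\cdot,z)\|_\alpha\lesssim|m|_\alpha\lambda^d\langle\lambda z\rangle^{-d-3}.$$
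In each case below we dominate a kernel by an integrable function of the difference variables, and then use Minkowski's inequality.

For (i), the kernel of $m^w$ is $K_m(x-\frac z2,z)$, which differs from $K_m(x,z)$ by $O(|z|^\alpha\|K_m(\cdot,z)\|_\alpha)$.

For (ii), the difference applied to $u$ is
$$\iint K_m(x,z)\big(K_n(x-z,z')-K_n(x,z')\big)u(x-z-z')\,dz\,dz',$$
and the bracket is $O(|z|^\alpha\|K_n(\cdot,z')\|_\alpha)$.

For (iii), direct computation and an integration by parts give
\begin{align*}
\mathcal Eu(x)&=\int K_m(x,z)\big(U(x)-U(x-z)\big)\cdot(\nabla u)(x-z)\,dz\\
&=\int\dv_z\Big(K_m(x,z)\big(U(x)-U(x-z)\big)\Big)u(x-z)\,dz.
\end{align*}
The last kernel is $O(\|\nabla U\|_0|m|_0\lambda^d\langle\lambda z\rangle^{-d-2})$, which proves the first bound. It has mean zero in $z$, so we may replace $u(x-z)$ by $u(x-z)-u(x)$, which proves the second. The same replacement proves (iv), since there $\int K_m\,dz=0$.

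For (v), let $u=v\circ\Phi$ and fix $x$. Put $\omega(z)=\Phi'(x)^{-1}(\Phi(x)-\Phi(x-z))$. Then
\begin{align*}
(m^\Phi(y,D)v)(\Phi(x))&=\int K_m(x,z)\,v(\Phi(x)-\Phi'(x)z)\,dz\\
&=\int K_m(x,\omega(z))\det\omega'(z)\,u(x-z)\,dz.
\end{align*}
We have $|\omega(z)-z|\le|z|/2$, as well as
$$|\omega(z)-z|\lesssim\|\nabla W\|_\alpha|z|^{1+\alpha},\qquad|\det\omega'(z)-1|\lesssim\|\nabla W\|_\alpha|z|^\alpha.$$
So the last kernel differs from $K_m(x,z)$ by $O(\|\nabla W\|_\alpha|m|_0|z|^\alpha\lambda^d\langle\lambda z\rangle^{-d-2})$, as required.
\end{proof}

\begin{thebibliography}{MMT08}

\bibitem[Ai19]{Ai1} A. Ai. Low regularity solutions for gravity water waves. \emph{Water Waves} 1 (2019), 145--215. Numbering refers to arXiv:1712.07821.

\bibitem[Ai20]{Ai2} A. Ai. Low regularity solutions for gravity water waves II: the 2D case. \emph{Ann. PDE} 6 (2020). arXiv:1811.10504.

\bibitem[AIT26]{AIT} A. Ai, M. Ifrim, and D. Tataru. Two-dimensional gravity waves at low regularity I: Energy estimates. \emph{Ann. Inst. H. Poincar\'e C} 43 (2026), 541--614.

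\bibitem[AB15]{AB} T. Alazard and P. Baldi. Gravity capillary standing water waves. \emph{Arch. Ration. Mech. Anal.} 217 (2015), 741--830.

\bibitem[ABZ14]{ABZ14} T. Alazard, N. Burq, and C. Zuily. On the Cauchy problem for gravity water waves. \emph{Invent. Math.} 198 (2014), 71--163.

\bibitem[ABZ18]{ABZ18} T. Alazard, N. Burq, and C. Zuily. Strichartz estimates and the Cauchy problem for the gravity water waves equations. \emph{Mem. Amer. Math. Soc.} 256 (2018), no. 1229.

\bibitem[AM78]{AM} D. G. Andrews and M. E. McIntyre. An exact theory of nonlinear waves on a Lagrangian-mean flow. \emph{J. Fluid Mech.} 89 (1978), 609--646.

\bibitem[BC99]{BC} H. Bahouri and J.-Y. Chemin. \'Equations d'ondes quasilin\'eaires et estimations de Strichartz. \emph{Amer. J. Math.} 121 (1999), 1337--1377.

\bibitem[IPT26]{IPT} M. Ifrim, B. Pineau, and D. Tataru. Rough global solutions for 3D gravity waves with nonlocalized data. arXiv:2611.36584, 2026.

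\bibitem[KT98]{KeT} M. Keel and T. Tao. Endpoint Strichartz estimates. \emph{Amer. J. Math.} 120 (1998), 955--980.

\bibitem[KT05]{KoT} H. Koch and D. Tataru. Dispersive estimates for principally normal pseudodifferential operators. \emph{Comm. Pure Appl. Math.} 58 (2005), 217--284.

\bibitem[Lan05]{La} D. Lannes. Well-posedness of the water-waves equations. \emph{J. Amer. Math. Soc.} 18 (2005), 605--654.

\bibitem[MMT08]{MMT} J. Marzuola, J. Metcalfe, and D. Tataru. Wave packet parametrices for evolutions governed by PDO's with rough symbols. \emph{Proc. Amer. Math. Soc.} 136 (2008), 597--604.

\bibitem[M\'et08]{Me} G. M\'etivier. \emph{Para-differential calculus and applications to the Cauchy problem for nonlinear systems}. Edizioni della Normale, Pisa, 2008.

\bibitem[Ngu15]{Ng} Q.-H. Nguyen. Sharp Strichartz estimates for water waves systems. arXiv:1512.02359, 2015.

\bibitem[Sha85]{Sh} J. Shatah. Normal forms and quadratic nonlinear Klein-Gordon equations. \emph{Comm. Pure Appl. Math.} 38 (1985), 685--696.

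\bibitem[ST05]{ST} H. F. Smith and D. Tataru. Sharp local well-posedness results for the nonlinear wave equation. \emph{Ann. of Math.} 162 (2005), 291--366.

\bibitem[Tat02]{Ta} D. Tataru. Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III. \emph{J. Amer. Math. Soc.} 15 (2002), 419--442.

\bibitem[Wu97]{Wu97} S. Wu. Well-posedness in Sobolev spaces of the full water wave problem in 2-D. \emph{Invent. Math.} 130 (1997), 39--72.

\bibitem[Wu99]{Wu99} S. Wu. Well-posedness in Sobolev spaces of the full water wave problem in 3-D. \emph{J. Amer. Math. Soc.} 12 (1999), 445--495.

\end{thebibliography}

\end{document}
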